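# Contact set and reflection measure of the stochastic Cahn–Hilliard equation with singular nonlinearity

Claude

*Autonomous unpublished manuscript*

*AMS subject classifications.* 60H15, 60J45, 60G17.
*Key words and phrases:* Cahn–Hilliard, reflection measures, singular nonlinearity, contact set, Harnack inequality, Bessel bridges.

## Résumé

Nous étudions l'équation de Cahn–Hilliard stochastique réfléchie en zéro pour une non-linéarité continue et décroissante quelconque. Un critère intégral caractérise l'annulation de la mesure de réflexion. Un second critère détermine, cas critiques compris, en combien de points la solution peut s'annuler au même instant. La méthode démontre aussi les deux conjectures de Dalang, Mueller et Zambotti pour l'équation du second ordre.

## Abstract

We study the conservative stochastic Cahn–Hilliard equation reflected at zero, for an arbitrary continuous nonincreasing nonlinearity $f$. The equation is well posed, and its reflection measure vanishes if and only if $\int_0 u^2f(u)\,du=\infty$. A second necessary and sufficient integral test decides whether the solution can vanish simultaneously at $k$ interior points and $j$ endpoints. We also compute the Hausdorff dimension of the set of such times. The solution never has more than seven zeros. For $f(u)=\kappa u^{-3}$ there is no reflection, but the solution is strictly positive only when $\kappa\ge 42$. The same method proves the two conjectures of Dalang, Mueller and Zambotti on the second order equation.

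## Introduction and main results

Thermal fluctuations in a separating binary alloy are modelled by adding a conservative noise to the Cahn–Hilliard equation. The nonlinearity is singular at the pure phases. The noise may drive the concentration onto the singularity, so a reflection term is needed. In dimension one, with a single singularity at $0$ and Neumann boundary conditions on $[0,1]$, the equation is
$$
\partial_tX=-\tfrac12\Delta\big(\Delta X+f(X)+\eta\big)+\partial_\theta\dot W,\qquad X\ge0,\quad \eta\ge0,\quad \int X\,d\eta=0. \tag{0.1}
$$

Debussche and Zambotti [DZ] solved (0.1) for $f=0$. Goudenège [G] solved it for $f(u)=-\ln u$ and $f(u)=u^{-\alpha}$, and proved that $\eta$ vanishes exactly when $\alpha\ge3$. The equation with two singularities, which we do not treat, is studied in [DG] and [GX]. These results do not say whether $X$ touches $0$ when $\eta$ vanishes, nor how many zeros it can have. The description of the contact set is raised as a challenging problem in [DZ], and we know of no later result on it.

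More is known for the second order equation, where a comparison principle holds. The exponent $3$ is critical for hitting zero [MP]. For the critical drift, Dalang, Mueller and Zambotti [DMZ] bounded the number of simultaneous zeros from above and below, building on [MT], [Z1] and [Z2]. They conjectured the exact answer.

In this article $f:(0,\infty)\to\mathbb R$ is **any continuous nonincreasing function**. We show that (0.1) is well posed (Theorem 2.1), and that
$$
\eta\equiv0\quad\Longleftrightarrow\quad\int_0^1u^2f(u)\,du=\infty
$$
(Theorem 4.1). Our main result is Theorem 3.1. Let $F(u)=\int_u^1(f(v)-f(1))\,dv$, and let $\psi$ solve $\psi''=2F\psi$ on $(0,1]$ with $\psi(0+)=0$ and $\psi(1)=1$. Then $X$ has, at some time, at least $k$ zeros in $(0,1)$ and $j$ zeros in $\{0,1\}$ if and only if
$$
\int_0^1\frac{u^7}{p(u)}\,du<\infty,\qquad\text{where}\quad p(u)=\Big(\frac{\psi(u)^2}{u}\Big)^k\big(u\psi(u)\big)^j. \tag{0.2}
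$$
For the usual nonlinearities, with $\kappa>0$ and $q=\sqrt{1+4\kappa}$, this gives:

| $f(u)$ | reflection | $k$ interior and $j$ boundary zeros occur |
|---|---|---|
| $0$, $-\ln u$, or $\kappa u^{-\alpha}$ with $0<\alpha<3$ | active | iff $k+2j<8$ |
| $\kappa u^{-3}$ | vanishes | iff $qk+\frac{q+3}{2}j<8$ |
| $\kappa u^{-\alpha}$ with $\alpha>3$ | vanishes | never |

So for $f(u)=u^{-3}$, the critical case of [G], the solution touches zero at up to three points at once, although $\eta=0$. For $63/4\le\kappa<42$ it touches zero only at the endpoints. In Section 5 we prove both conjectures of [DMZ].

The construction of solutions follows [DZ] and [G]; the underlying Markov process can also be obtained from [ASZ]. To exclude contact, we use test functions built from local averages at all scales, in a capacity argument of classical type. To produce contact, we lift a path that nearly touches $0$ by a local modification that preserves its mass. We then compare the two paths through Wang's Harnack inequality [W]. Neither argument uses a comparison principle for (0.1).

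## 1 Preliminaries

### 1.1 Notation

We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the scalar product and norm of $L^2(0,1)$, $A$ for the Neumann Laplacian, and $\bar h=\int_0^1h$. If $\bar h=0$, then $|h|_{-1}=\|\int_0^{\cdot}h\|$. We fix $c>0$ and set
$$
\mathcal C=C([0,1]),\qquad K_c=\{x\in\mathcal C:\ x\ge0,\ \bar x=c\},\qquad O_{s,t}=[s,t]\times[0,1].
$$
The completion of $\{x\in L^2:\bar x=c\}$ for $|\cdot|_{-1}$ is $H_c$. The constant $C$ may change from line to line.

Adding a constant to $f$ does not change (0.1), so we assume $f(1)=0$. Then $F(u)=\int_u^1f\ge0$. We write $F=F_0+F_1$, where $F_0=F\mathbf 1_{(0,1]}$ is continuous and nonincreasing.

Let $\mathbf B$ be a Brownian motion, let $\mu_c$ be the law of $\mathbf B-\bar{\mathbf B}+c$, and put
$$
\nu(dx)=\frac1Z\exp\Big(-\int_0^1F(x(\theta))\,d\theta\Big)\mathbf 1_{\{\min x>0\}}\,\mu_c(dx).
$$
The function $c\mapsto\mathbb P(\min(\mathbf B-\bar{\mathbf B})\ge-c)$ is positive and log-concave on $(0,\infty)$, hence continuous. Therefore $\mu_c(\min x=0)=0$.

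### 1.2 An auxiliary diffusion

For $u\le1$, let $\psi(u)=\mathbb E_u[\exp(-\int_0^{T_1}F(\mathbf B));\,T_1<T_0]$, where $T_a$ is the hitting time of $a$. By the maximum principle, this is the only solution of $\psi''=2F_0\psi$ with $\psi(0+)=0$ and $\psi(1)=1$. We extend it to $(0,\infty)$ as a solution. It is positive, increasing and convex. Set
$$
b=\psi'/\psi,\qquad \lambda(u)=u\,b(u).
$$

**Lemma 1.1.**

(a) We have $\lambda\ge1$, $b^2\ge2F_0$, $-b^2\le b'\le0$, and $\psi(u)\ge e^{\lambda(u)/2}\psi(u/2)$.

(b) Let $\tilde\psi>0$ solve $\tilde\psi''=2\tilde F\tilde\psi$ on $(0,1]$, with $\tilde F\ge0$ and $\tilde\psi(0+)=0$. If $\int_0^1u|F-\tilde F|\,du<\infty$, then $\psi\asymp\tilde\psi$ on $(0,1]$.

(c) $\psi'(0+)>0$ if and only if $\int_0^1u^2f(u)\,du<\infty$.

*Proof.* (a) Convexity gives $\lambda\ge1$. Since $F_0$ is nonincreasing,
$$
\psi'(u)^2\ge\int_0^u2F_0\,(\psi^2)'\ge2F_0(u)\psi(u)^2 .
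$$
The bounds on $b'=2F_0-b^2$ follow, and then $\int_{u/2}^ub\ge\lambda(u)/2$.

(b) The Wronskian vanishes at $0$ and has derivative $2(F-\tilde F)\psi\tilde\psi$. By convexity,
$$
|(\ln\psi/\tilde\psi)'(u)|\le2\int_0^u|F-\tilde F|(v)\,(v/u)^2\,dv,
$$
which is integrable on $(0,1)$.

(c) We have $2\int_0^1uF=\int_0^1u^2f$. If this is finite, apply (b) with $\tilde F=0$. Conversely, $2\psi'(0+)\int_0^1uF\le\int_0^1\psi''<\infty$. $\square$

For $v>0$, let $Q_v$ be the law of the solution of $dY=b(Y)\,d\theta+d\mathbf B$ with $Y_0=v$. It is stochastically increasing in $v$. Since $b(y)\ge1/y$, the process $Y$ dominates a three-dimensional Bessel process started at $0$. On $[0,\tau]$, the density of $Q_v$ with respect to Wiener measure is
$$
\frac{\psi(Y_\tau)}{\psi(v)}\exp\Big(-\int_0^\tau F_0(Y)\Big)\mathbf 1_{\{\min Y>0\}}. \tag{1.1}
$$
In particular, $Y$ is reversible for the measure $\psi(y)^2dy$.

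Let $\gamma$ be adapted, with $\int\gamma^2\le M$, and let
$$
dY'=(b(Y')+\gamma)\,d\theta+d\mathbf B,\qquad Y'_0=v'. \tag{1.2}
$$
By Girsanov's theorem, $Y'$ has law $Q_{v'}$ under $\mathcal Z\mathbb P$, where the density $\mathcal Z$ satisfies $\mathbb E\mathcal Z^{-s}\le e^{s(s+1)M/2}$ for $s>0$.

Suppose $v\le v'$. The *coalescing control* on $[0,\tau)$ is $\gamma=-(Y'-Y)/(\tau-\theta)$. Since $b$ is nonincreasing, it gives
$$
0\le Y'_\theta-Y_\theta\le(v'-v)(1-\theta/\tau),\qquad\int_0^\tau\gamma^2\le(v'-v)^2/\tau. \tag{1.3}
$$

**Lemma 1.2.** Let $w(\tau,v)=\psi(v)\,Q_v[1/\psi(Y_\tau)]$. Then $w\le1$, and $w(\tau,v)\le(1+e^{2/\tau})\psi(v)$ for $v\le1$.

*Proof.* The first bound follows from (1.1). Let $g=\psi^{-1}\mathbf 1_{(0,1]}$ and $v'\in[1,2]$. By (1.3) and the Cauchy–Schwarz inequality,
$$
Q_v[g(Y_\tau)]^2\le e^{4/\tau}Q_{v'}[g^2(Y_\tau)].
$$
Integrate over $[1,2]$ against $\psi(v')^2dv'\ge dv'$. By reversibility, the right side is then at most $e^{4/\tau}\int g^2\psi^2=e^{4/\tau}$. Finally, $1/\psi\le g+1$. $\square$

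### 1.3 Local structure of the measure $\nu$

A *pattern of type* $(k,j)$ is a family of $N=k+j\ge1$ disjoint sets $I_i$. The first $k$ are nondegenerate compact intervals in $(0,1)$ with dyadic endpoints. The other $j$ are taken from $\{0\}$ and $\{1\}$. We put $n_i=2$ for an interval and $n_i=1$ for an endpoint.

We choose disjoint compact intervals $J_i\ne[0,1]$, called *windows*, such that $J_i$ is a neighbourhood of $I_i$ in $[0,1]$, and $J_i\subset(0,1)$ for $i\le k$. Let $J=\bigcup J_i$. The endpoints of windows that lie in $(0,1)$ are called *tips*, and $r_0>0$ is their distance to $\bigcup I_i$. Let $z(x)$ be the vector formed by the values of $x$ at the tips and by $\int_Jx$.

Let $\Lambda_i$ be Wiener measure on $C(J_i)$, with Lebesgue measure as initial distribution, weighted by $\mathbf 1_{\{\min x>0\}}\exp(-\int_{J_i}F_0(x))$.

**Lemma 1.3.** There are a bounded function $\rho$ and a probability kernel $\mathcal K$ such that
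$$
\nu(dx)=\rho(z(x))\,e^{-\int_JF_1(x)}\prod_i\Lambda_i(dx|_{J_i})\;\mathcal K\big(z(x),dx|_{J^c}\big).
$$
On every compact subset of $\{\text{tip values}>0,\ \int_Jx<c\}$, the function $\rho$ is bounded away from $0$, and $\mathcal K(z,\cdot)\le C\,G(z,\cdot)$. Here $G(z,\cdot)$ is a fixed Gaussian measure translated by an affine function of $z$.

*Proof.* Wiener measure on $[0,1]$ with Lebesgue initial distribution equals $\int\mu_c\,dc$. Under it, given $x|_J$, the path on $J^c$ consists of independent Brownian bridges and Brownian motions. Its integral over $J^c$ is a nondegenerate Gaussian variable.

Hence $\mu_c$ is the product of the Wiener measures on the windows, a bounded positive continuous factor $\rho_0(z)$, and a kernel $G(z,\cdot)$ as in the statement. The support of $G(z,\cdot)$ consists of all continuous paths with the prescribed tip values and with integral $c-\int_Jx$. Take
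$$
\rho(z)\,\mathcal K(z,dy)=Z^{-1}\rho_0(z)\,e^{-\int_{J^c}F(y)}\mathbf 1_{\{\inf y>0\}}\,G(z,dy).
$$
Then $\rho$ is bounded, and it is lower semicontinuous by Fatou's lemma. It is positive on the stated set, because there the support contains a strictly positive path. $\square$

For $r\in J_i$, the *arms* of $x$ at $r$ are the paths $\theta\mapsto x(r\pm\theta)$, stopped at the ends of $J_i$. If $r\in I_i$, there are $n_i$ arms. The Markov property and (1.1) give the following description of $\Lambda_i$:

> The value $v=x(r)$ is distributed as $\psi(v)^n\,dv$, where $n$ is the number of arms. Given $v$, the arms are independent with law $Q_v$. Each arm carries the weight $1/\psi(\text{its final value})$.

Thus the density of $x(r)$ is a product of factors $w(\tau,v)$, one for each arm. By Lemma 1.2,
$$
\Lambda_i\big(x(r)\le u\big)\le C\,u\,\psi(u)^{n_i}\qquad\text{for }u\le1,\ \operatorname{dist}(r,I_i)\le r_0/2. \tag{1.4}
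$$

## 2 Solutions of the equation with a reflection measure

**Definition 2.1.** Let $W$ be a cylindrical Wiener process on $L^2(0,1)$, and set $f(0)=f(0+)$. A solution of (0.1) started from $x\in K_c$ is an adapted pair $(X,\eta)$ such that, almost surely:

- $X\in C([0,\infty);H_c)$, $X_0=x$, and $X$ is continuous and nonnegative on $(0,\infty)\times[0,1]$;
- $\eta$ is a positive measure carried by $\{X=0\}$, and both $\eta$ and $|f(X)|\,dt\,d\theta$ are finite on $O_{s,t}$ for $0<s<t$;
- for $h\in D(A^2)$ and $0<s<t$, with $\xi=f(X)\,dt\,d\theta+\eta$,
$$
\langle X_t-X_s,h\rangle=-\frac12\int_s^t\langle X_r,A^2h\rangle\,dr-\frac12\int_{O_{s,t}}Ah\,d\xi-\langle h',W_t-W_s\rangle. \tag{2.1}
$$

The solution is *strong* if it is adapted to the filtration of $W$.

A *cylinder function* is a bounded Lipschitz function $\phi$ of finitely many variables $\langle x,h_i\rangle$, with $h_i\in W^{1,2}(0,1)$. We set $\mathcal E(\phi)=\int\|\partial_\theta\nabla\phi\|^2\,d\nu$.

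**Theorem 2.1.** For every $x\in K_c$, equation (0.1) has a strong solution, and it is pathwise unique. The solutions form a Markov process, whose semigroup we denote by $P_t$. Moreover:

(P1) The measure $\nu$ is reversible. The stationary solution is ergodic and jointly continuous.

(P2) For Borel $g\ge0$, $t>0$ and $x,y\in K_c$,
$$
(P_tg(x))^2\le P_t(g^2)(y)\,\exp\big(|x-y|_{-1}^2/t\big).
$$
In particular, $P_t(x,\cdot)$ is equivalent to $\nu$.

(P3) For the stationary solution and every cylinder function $\phi$,
$$
\mathbb E\sup_{t\le T}\phi(X_t)^2\le C\big(\nu(\phi^2)+T\mathcal E(\phi)\big),
$$
with a universal constant $C$.

*Proof.* **Step 1. Lipschitz approximation.** Choose Lipschitz nonincreasing functions $f_n$ with $f_n(1)=0$ and slope $-n$ on $(-\infty,1/n]$, converging to $f$ locally uniformly on $(0,\infty)$. Put $F_n(u)=\int_u^1f_n\ge0$, and let $\nu_n$ be the probability measure proportional to $e^{-\int F_n(x)}\mu_c(dx)$. Since $\mu_c(\min x=0)=0$, dominated convergence shows that $\nu_n\le C\mu_c$ and that $\nu_n\to\nu$ in total variation.

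We use the following standard facts about the equation with nonlinearity $f_n$ and no reflection ([DZ, Section 3], [G, Section 1.3]). It is well posed in $H_c$, and its flow contracts $|\cdot|_{-1}$. It is reversible for $\nu_n$, with Dirichlet form $\frac12\int\|\partial_\theta\nabla\phi\|^2d\nu_n$, whose domain contains the Lipschitz functions on $H_c$.

Let $X^n$ be the stationary solution. The Lyons–Zheng decomposition [FOT, Theorem 5.7.1] reads
$$
\phi(X^n_t)-\phi(X^n_0)=\tfrac12M_t-\tfrac12(M'_T-M'_{T-t}).
$$
Here $M$ and $M'$ are a forward and a backward martingale, whose brackets are the time integrals of $\|\partial_\theta\nabla\phi\|^2$ along the path. Doob's inequality gives (P3) for $X^n$.

We prove (P2) for the approximation by the coupling of [ATW]; see also [GX]. Let $X$ start from $x$. Let $X'$ start from $y$, with the extra drift $(X_s-X'_s)/(t-s)$. By contraction, $|X_s-X'_s|_{-1}\le|x-y|_{-1}(1-s/t)$. So $X'_t=X_t$, and the extra drift has norm at most $|x-y|_{-1}/t$. The noise is cylindrical for $|\cdot|_{-1}$, and Girsanov's theorem with the Cauchy–Schwarz inequality gives (P2).

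**Step 2. Uniform bounds.** Fix $T$. By the Lyons–Zheng decomposition, $\langle X^n_t-X^n_s,h\rangle$ is $O(\|h'\|\,|t-s|^{1/2})$ in every $L^m(\mathbb P)$. Since $\nu_n\le C\mu_c$, the increment $X^n_t(\theta)-X^n_t(\theta')$ is $O(|\theta-\theta'|^{1/2})$. Taking for $h$ an averaging kernel of width $|t-s|^{1/4}$ shows that $X_t^n(\theta)-X_s^n(\theta)$ is $O(|t-s|^{1/8})$. By Kolmogorov's criterion,
$$
R_n=1+\|X^n\|_{C^{1/10}(O_{0,T})}+\sup_{t\le T}\|W_t\|_{H^{-1}}
$$
has all its moments bounded uniformly in $n$.

Let $\xi^n=f_n(X^n)\,dt\,d\theta$. Cut $[0,T]$ into $O(R_n^{10})$ intervals $[s,t]$ on which $X^n$ varies in time by at most $\min(1,c/4)$. Since the mean is $c$, each of them has a space interval of length at least $C^{-1}R_n^{-10}$ on which $X^n\ge c/2$. Let $\zeta$ be a rescaled smooth probability density supported inside that space interval. Apply (2.1) with $Ah=1-\zeta$. This gives, for some fixed $m$,
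$$
\xi^n(O_{s,t})\le CR_n^{m}+(t-s)f_n(c/2).
$$
If $\max X^n_r\le L$ for some $r\in[s,t]$, then $f_n(X^n)\ge f_n(L+1)$ on $O_{s,t}$. Hence, for some fixed $m'$,
$$
\int_{O_{0,T}}\mathbf 1_{\{\max X^n_t\le L\}}\,d|\xi^n|\le C_LR_n^{m'}. \tag{2.2}
$$

**Step 3. The stationary solution.** By Step 2 and Skorohod's theorem, we may assume that along a subsequence, on compact time intervals, $X^n\to X$ uniformly, the noises converge, and $\xi^n\to\xi$ weakly.

Each $X_t$ has law $\nu$. So $X\ge0$, and $X>0$ almost everywhere. On the open set $\{X>0\}$ we have $\xi=f(X)\,dt\,d\theta$. Near $\{X=0\}$ the measures $\xi^n$ are positive. Thus $\eta=\mathbf 1_{\{X=0\}}\xi$ is positive, $f(X)$ is integrable, and (2.1) holds for all $s,t$ outside a countable set.

The terms of (2.1) that do not involve $\xi$ are continuous in time. So the restriction of $\eta$ to $\{t\}\times[0,1]$ annihilates every $Ah$, and is a multiple of Lebesgue measure. It is carried by $\{X_t=0\}$ and $\bar X_t>0$, so it is zero. Hence (2.1) holds for all $s,t$. Reversibility and (P3) pass to the limit.

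**Step 4. Uniqueness and general initial conditions.** Take two solutions with the same noise. As in [DZ, Proposition 4.1] and [G, Proposition 2.1], test the difference against its Fejér means. Monotonicity of $f$ and the contact condition give $\int(X^1-X^2)\,d(\xi^1-\xi^2)\le0$, and therefore
$$
|X^1_t-X^2_t|_{-1}\le e^{-\pi^4t/2}|X^1_0-X^2_0|_{-1}. \tag{2.3}
$$
If $X^1=X^2$, then $\eta^1-\eta^2$ has the form $m(dt)\,d\theta$. Integrating $X^1$ against it shows that $c\,m=0$.

By the Yamada–Watanabe argument, there is a strong solution for $\nu$-almost every $x$. By (2.3), the flow extends to the support of $\nu$ in $H_c$, which contains $K_c$.

For $g$ bounded and Lipschitz on $H_c$, the functions $P^n_tg$ are equi-Lipschitz, and by Step 3 they converge weakly in $L^2(\nu)$ to $P_tg$. So they converge pointwise on the support of $\nu$. This proves the inequality in (P2) for such $g$, and then for Borel $g$ by approximation. Applied to indicator functions, it gives $P_t(x,\cdot)\sim\nu$.

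Consequently, the extended flow solves (0.1) after every time $s>0$, and so it is a solution. Finally, (2.3) makes the stationary solution a shift-equivariant function of a two-sided noise. It is therefore ergodic. $\square$

By (P2), after any time $s>0$ the law of a solution is equivalent to that of the stationary one. **It is therefore enough to prove the results of Sections 3 and 4 for the stationary solution.**

## 3 The contact set

Let $k\ge0$ and $j\in\{0,1,2\}$, with $k+j\ge1$. Let $\mathcal T_{k,j}$ be the set of times $t>0$ at which $X_t$ has at least $k$ zeros in $(0,1)$ and at least $j$ zeros in $\{0,1\}$. The function $p$ of (0.2) is increasing, and $p(0+)=0$.

**Theorem 3.1.** Let $X_0=x\in K_c$.

(i) If $\int_0^1u^7p(u)^{-1}du=\infty$, then $\mathcal T_{k,j}$ is almost surely empty.

(ii) Otherwise, $\mathcal T_{k,j}$ meets each open time interval with positive probability. Almost surely it is unbounded, and its Hausdorff dimension is
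$$
d=1-\frac18\limsup_{u\to0}\frac{\ln p(u)}{\ln u}.
$$

For a pattern, write $\Gamma=\{x:\ \min_{I_i}x=0\text{ for all }i\}$. Then $\mathcal T_{k,j}$ is the union of the sets $\{t>0:X_t\in\Gamma\}$ over the countably many patterns of type $(k,j)$.

### 3.1 Test functions and absence of contact

Fix a pattern. For dyadic $\ell$ and $r\in I_i\cap\ell\mathbb Z$, let
$$
\chi_{\ell,r}(\theta)=\ell^{-1}\big(1-|\theta-r|/\ell\big)^+,
$$
multiplied by $2$ if $r\in\{0,1\}$. For small $\ell$ this is a probability density on $J_i$, and $\|\chi_{\ell,r}'\|^2\le4\ell^{-3}$.

Let $u$ be a small power of $1/4$, and let $\ell_*\le u^2$ be a cutoff. Define
$$
\Phi_i^u(x)=\min_{m,r}\Big[\langle x,\chi_{\ell,r}\rangle+u\,(1-2^{-m/4})\Big],
$$
where $m\ge0$, $\ell=2^{-m}u^2\ge\ell_*$ and $r\in I_i\cap\ell\mathbb Z$. Let $g$ equal $1$ on $(-\infty,2]$ and $0$ on $[3,\infty)$, and be affine in between. Our test function is the cylinder function
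$$
\phi_u=g\big(u^{-1}\max_i\Phi^u_i\big).
$$

**Proposition 3.1.** Uniformly in $u$ and $\ell_*$,
$$
\nu(\phi_u>0)\le Cp(10u),\qquad\mathcal E(\phi_u)\le Cu^{-8}p(10u).
$$

*Proof.* Let $E_i(m,r)\subset C(J_i)$ be the event that $\Phi^u_i\le3u$ and that $(m,r)$ is a minimizer. We claim that
$$
\Lambda_i(E_i(m,r))\le C\exp(-2^{m/4}/6)\,u\,\psi(10u)^{n_i}. \tag{3.1}
$$

Write $\chi=\chi_{\ell,r}$. If $x>0$ and $\langle x,\chi\rangle\le5u$, then $x\le10u$ on a set of $\chi$-measure at least $1/2$. So (1.4) gives
$$
\Lambda_i\big(\langle x,\chi\rangle\le5u\big)\le Cu\,\psi(10u)^{n_i}. \tag{3.2}
$$
This proves (3.1) for $m=0$.

Let $m\ge1$. Put $\tilde\chi=\chi_{2\ell,r}$ if $r\in2\ell\mathbb Z$, and $\tilde\chi=\frac12(\chi_{2\ell,r-\ell}+\chi_{2\ell,r+\ell})$ otherwise. Comparing the minimizer with level $m-1$, we get on $E_i(m,r)$
$$
\langle x,\tilde\chi-\chi\rangle\ge u\,2^{-m/4}(2^{1/4}-1)\ge\sqrt\ell\;2^{m/4}/6 .
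$$
On the real line, a tent of width $2\ell$ is the average of three tents of width $\ell$, with weights $\frac14,\frac12,\frac14$. Hence $\tilde\chi=\mathbb E\,\chi(\cdot-S)$ for a symmetric random variable $S$ with $|S|\le2\ell$. Thus $\tilde\chi-\chi=h''$, where $h$ is the convolution of $\chi$ with $\theta\mapsto\mathbb E(\theta-S)^+-\theta^+$. The function $h$ is supported within $3\ell$ of $r$, and
$$
0\le h\le2\ell,\qquad\|h'\|^2\le6\ell,\qquad h'=0\text{ at the ends of }J_i.
$$
For $r\in\{0,1\}$, the last property holds by symmetry.

Adding the nonnegative function $h/\sqrt\ell$ to a path preserves positivity and does not increase $\int F_0$. The Cameron–Martin formula therefore gives
$$
\Lambda_i\big(E_i(m,r)+h/\sqrt\ell\big)\ge\exp\big(2^{m/4}/6-3\big)\,\Lambda_i(E_i(m,r)).
$$
On the translated event, $\langle x,\chi\rangle\le3u+2\sqrt\ell\le5u$. So (3.2) proves (3.1).

At level $m$ there are at most $C2^mu^{-2}$ values of $r$ if $n_i=2$, and one value if $n_i=1$. Hence
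$$
\prod_i\sum_{m,r}2^{3m}\Lambda_i(E_i(m,r))\le Cp(10u).
$$
If $\phi_u>0$, then in every window one of the events $E_i(m,r)$ occurs. Almost everywhere, $\nabla\phi_u$ is either $0$ or $-\chi_{\ell,r}/u$ for a minimizer in one window. In the latter case $\|\partial_\theta\nabla\phi_u\|^2\le4\cdot2^{3m}u^{-8}$. By Lemma 1.3, the law of $x|_J$ under $\nu$ is at most $C\prod\Lambda_i$. Both bounds follow. $\square$

If $x$ is continuous and $\min_{I_i}x<u$ for all $i$, then $\phi_u(x)=1$ for all small enough $\ell_*$. By Fatou's lemma and (P3),
$$
\nu\big(\min_{I_i}x<u\ \text{for all }i\big)\le Cp(10u), \tag{3.3}
$$
$$
\mathbb P\big(X_t\in\Gamma\text{ for some }t\le u^8\big)\le Cp(10u). \tag{3.4}
$$

*Proof of Theorem 3.1 (i).* Let $u_n=4^{-n}$ and $a_n=u_n^8/p(10u_n)$. Since $p$ is monotone, $\sum a_n=\infty$. With a common cutoff $\ell_*$, put
$$
\phi=\sum_{n=n_0}^{n_1}a_n\phi_{u_n}\Big/\sum_{n=n_0}^{n_1}a_n .
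$$
Every competitor in $\Phi_i^{u/4}$ is a competitor in $\Phi_i^u$, so $\Phi_i^u\le\Phi_i^{u/4}+u$. Hence $\phi_u=1$ in a neighbourhood of every point where $\phi_{u/4}>0$. The gradients of the $\phi_{u_n}$ therefore have almost disjoint supports, and Proposition 3.1 gives
$$
\nu(\phi^2)\le Cp(10u_{n_0}),\qquad\mathcal E(\phi)\le C\Big/\sum_{n=n_0}^{n_1}a_n .
$$
At each point of $\Gamma$ we have $\phi=1$ for small $\ell_*$. By (P3) and Fatou's lemma, the probability that $X$ visits $\Gamma$ during $[0,T]$ is at most $C_T$ times the sum of these two bounds. Let $n_1\to\infty$, and then $n_0\to\infty$. $\square$

### 3.2 A lifting estimate

In this subsection we assume that (0.2) holds. We construct measures that concentrate near $\Gamma$, and show that the semigroup spreads them out quickly.

**Paths with prescribed values.** Choose $L\ge1$ such that $Q_1(\max_{[0,1]}Y\le L)\ge3/4$. Then choose a pattern of type $(k,j)$ and windows so short that $L|J|\le c/2$. By the Bessel comparison, there is $a>0$ such that $Q_v(Y_\tau\ge a)\ge3/4$ for all $v>0$ and $\tau\ge r_0$.

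Let $r\in\prod I_i$ and $v\in(0,\infty)^N$. We define a law $\mathbf Q_{r,v}$ on $\mathcal C$ as follows. At each $r_i$, draw $n_i$ independent arms with law $Q_{v_i}$. Then complete the path on $J^c$ with the kernel $\mathcal K$. By Section 1.3,
$$
\nu=\omega\int\prod_i\psi(v_i)^{n_i}\,\mathbf Q_{r,v}\,dv,\qquad\omega(x)=\rho(z(x))\,e^{-\int_JF_1(x)}\prod_{\text{tips }\theta}\psi(x(\theta))^{-1}.
$$
The weight $\omega$ is bounded away from $0$ on
$$
S=\Big\{\max_Jx\le L+1,\quad x\ge a\text{ at the tips},\quad\int_Jx\le c/2\Big\}.
$$

Let $\mathbf Q^s$ be the mixture of the $\mathbf Q_{r,v}$ with $r$ uniform in $\prod I_i$ and $v$ uniform in $[s,2s]^N$. Put
$$
\mathcal L_s(x)=\prod_{i\le k}\Big(1+s^{-2}\,\big|\{\theta\in I_i:x(\theta)\le s\}\big|\Big).
$$
For fixed $r$, the average over $v$ of $\mathbf 1_S\mathbf Q_{r,v}$ is at most
$$
Cs^{-N}\psi(s)^{-2k-j}\,\mathbf 1_{\{x(r_i)\le2s\ \forall i\}}\,\nu .
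$$
The average of this indicator over $r$ is at most $Cs^{2k}\mathcal L_{2s}$. Therefore
$$
\mathbf 1_S\,\mathbf Q^s\le C\,\frac{\mathcal L_{2s}}{p(s)}\,\nu. \tag{3.5}
$$
The total time spent in $[0,s]$ by a three-dimensional Bessel process is $s^2$ times a variable with all moments finite. So all moments of $\mathcal L_s$ under $\mathbf Q_{r,v}$ are bounded uniformly in $s$, $r$ and $v$.

**Good blocks.** Let $\ell_u=\lambda(u)^4u^2\ge u^2$. For $n\ge1$, call the block $[n\ell_u,(n+1)\ell_u]$ *good* for an arm $Y$ if $Y>5u$ on it. Given the arm up to time $(n-1)\ell_u$, this has probability bounded below by a positive absolute constant, by the Bessel comparison. Using the odd values of $n$, we obtain
$$
Q_v(\text{the first good block has index}\ge n)\le Ce^{-c_1n}, \tag{3.6}
$$
with $c_1>0$, uniformly in $u$ and $v$.

By (0.2), $p(u)\ge u^8/C$. So $\psi$ is bounded below by a power of $u$ near $0$, and Lemma 1.1 (a) gives $\lambda(u)=O(\ln(1/u))$. Hence $\ell_u\le u$ for small $u$.

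By (3.6), we can now fix a dyadic $u_0\le1/8$ such that the following event has $Q_v$-probability at least $3/4$, for every $v$: for every dyadic $u\le u_0$, the first good block lies in $[0,r_0]$.

Let $S_r\subset S$ be the event that every arm at $r$ has this property, stays below $L$, and ends above $a$. For dyadic $\varepsilon\le u_0$, define
$$
\sigma_\varepsilon=\text{the average of }\mathbf 1_{S_r}\mathbf Q_{r,v}\text{ over }r\in\textstyle\prod I_i\text{ and }v\in[\varepsilon,2\varepsilon]^N .
$$
Its total mass is at least $4^{-2k-j}$. By (3.5) it has a density $D_\varepsilon$ with respect to $\nu$. This density vanishes unless $\min_{I_i}x<2\varepsilon$ for all $i$, and
$$
\|D_\varepsilon\|_{L^2(\nu)}^2=\sigma_\varepsilon(D_\varepsilon)\le C\,\frac{\sigma_\varepsilon(\mathcal L_{2\varepsilon})}{p(\varepsilon)}\le\frac{C}{p(\varepsilon)}. \tag{3.7}
$$

**Proposition 3.2.** Let $t_u=32\,c_1^{-1}\lambda(u)^4u^8$. For dyadic $\varepsilon\le u\le u_0$ and $t\ge t_u$,
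$$
\|P_tD_\varepsilon\|_{L^2(\nu)}^2\le C/p(u).
$$

*Proof.* Draw $r$ uniformly in $\prod I_i$, $v$ uniformly in $[\varepsilon,2\varepsilon]^N$, and $v'$ uniformly in $[2u,4u]^N$, independently. Draw $x$ with law $\mathbf Q_{r,v}$.

Fix a vector $\mathbf n$ of positive integers, one for each arm, and let $|\mathbf n|$ be their sum. Let $E_{\mathbf n}$ be the event that $x\in S_r$ and that the indices of the first good blocks are given by $\mathbf n$. By (3.6), $\mathbb P(E_{\mathbf n})\le Ce^{-c_1|\mathbf n|}$.

**Step 1. Lifting the arms.** Let $Y$ be an arm at $r_i$, and let $n$ be its entry in $\mathbf n$. We define $Y'$ by (1.2), started from $v'_i$, with a control in two parts.

On $[0,u^2)$ we use the coalescing control. By (1.3), $0\le Y'-Y\le4u$ and $\int\gamma^2\le16$. The added mass $\Delta=\int_0^{u^2}(Y'-Y)$ is at most $2u^3$. We then put $\gamma=0$, so that $Y'=Y$ until the $n$-th block.

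In that block we remove the added mass. Let $\zeta$ be the tent-shaped probability density on the block, so that $\zeta\le2/\ell_u$ and $|\zeta'|\le4/\ell_u^2$. From the start of the block, and for as long as $Y>5u$, use
$$
\gamma=b(Y)-b(Y-\Delta\zeta)-\Delta\zeta'.
$$
Put $\gamma=0$ afterwards. While this control acts, $Y'=Y-\Delta\zeta\ge u$. Since $|b'|\le b(u)^2$ on $[u,\infty)$,
$$
|\gamma|\le b(u)^2\,\frac{4u^3}{\ell_u}+\frac{8u^3}{\ell_u^2}\le\frac{12\lambda(u)^2u}{\ell_u}.
$$
So this part contributes at most $144$ to $\int\gamma^2$.

The whole control is adapted, and $\int\gamma^2\le160$. Let $\mathcal Z$ be the product of the Girsanov densities of all the arms. Under $\mathcal Z\mathbb P$, given $r$ and $v'$, the lifted arms are independent with laws $Q_{v'_i}$. The moments of $\mathcal Z^{-1}$ are bounded by constants.

**Step 2. The lifted path.** Let $x'$ consist of the lifted arms on $J$, and of $x$ on $J^c$. On $E_{\mathbf n}$, each lifted arm has the same integral and the same final value as the original one. Hence, on $E_{\mathbf n}$,
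$$
z(x')=z(x),\qquad x'\in S\cap K_c,\qquad\max|x'-x|\le4u .
$$
Along each arm, the primitive of $x'-x$ is bounded by $2u^3$, and it vanishes after time $(n+1)\ell_u$. Therefore
$$
|x-x'|_{-1}^2\le8u^6\ell_u|\mathbf n|=8\lambda(u)^4u^8|\mathbf n|. \tag{3.8}
$$
Since $z(x')=z(x)$, the part of $x'$ on $J^c$ is drawn from $\mathcal K(z(x'),\cdot)$. So for every Borel $H\ge0$,
$$
\mathbb E\big[\mathbf 1_{E_{\mathbf n}}\mathcal Z\,H(x')\big]\le\mathbf Q^{2u}(\mathbf 1_SH). \tag{3.9}
$$

**Step 3. Use of the Harnack inequality.** Let $g\ge0$ and $t\ge t_u$. By (P2) and (3.8), on $E_{\mathbf n}$,
$$
P_tg(x)\le e^{c_1|\mathbf n|/8}\,\big(P_t(g^2)(x')\big)^{1/2}.
$$
By the Cauchy–Schwarz inequality,
$$
\mathbb E[\mathbf 1_{E_{\mathbf n}}P_tg(x)]\le e^{c_1|\mathbf n|/8}\;\mathbb E\Big[\mathbf 1_{E_{\mathbf n}}\mathcal Z\,\frac{P_t(g^2)(x')}{\mathcal L_{4u}(x')}\Big]^{1/2}\;\mathbb E\Big[\mathbf 1_{E_{\mathbf n}}\frac{\mathcal L_{4u}(x')}{\mathcal Z}\Big]^{1/2}.
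$$
By (3.9), (3.5) and the invariance of $\nu$, the first expectation on the right is at most $C\nu(g^2)/p(2u)$. For the second, note that $\mathcal L_{4u}(x')\le4^k\mathcal L_{8u}(x)$ on $E_{\mathbf n}$. It is therefore at most $C\,\mathbb P(E_{\mathbf n})^{1/2}\le Ce^{-c_1|\mathbf n|/2}$.

Summing over $\mathbf n$ gives $\sigma_\varepsilon(P_tg)\le C\nu(g^2)^{1/2}p(u)^{-1/2}$. Since $P_t$ is symmetric, the proposition follows by duality. $\square$

### 3.3 Existence and dimension of contact times

*Proof of Theorem 3.1 (ii).* **Step 1. Energy bound.** Let $\beta\in[0,1)$ satisfy
$$
\int_0^1u^{7-8\beta}p(u)^{-1}du<\infty. \tag{3.10}
$$
This holds for $\beta=0$, and for every $\beta\in(0,d)$. Put $u_m=2^{-m}u_0$ and $\varepsilon=u_M$, and let
$$
e(t)=\nu(D_\varepsilon P_tD_\varepsilon)=\|P_{t/2}D_\varepsilon\|^2_{L^2(\nu)}.
$$
Given $t$, let $m$ be the least index $m\le M$ with $t\ge2t_{u_m}$, or $m=M$ if there is none. By Proposition 3.2 and (3.7), $e(t)\le C/p(u_m)$. Also $t<2t_{u_{m-1}}$ if $m\ge1$. Hence
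$$
\int_0^1t^{-\beta}e(t)\,dt\le C+C\sum_{m\ge1}\frac{\lambda(u_{m-1})^4\,u_m^{8(1-\beta)}}{p(u_m)} .
$$
By Lemma 1.1 (a),
$$
\lambda(u_{m-1})^4\le16\lambda(u_m)^4\le Ce^{\lambda(u_m)/2}\le C\,\frac{p(u_m)}{p(u_{m+1})}.
$$
So the series is at most $C\sum u_m^{8(1-\beta)}/p(u_{m+1})$. This is finite by (3.10), and it does not depend on $\varepsilon$.

**Step 2. Second moment argument.** Consider the random measure $m_\varepsilon(dt)=D_\varepsilon(X_t)\,dt$ on $[0,1]$. Its expected mass is at least $4^{-2k-j}$. By Step 1,
$$
\sup_\varepsilon\mathbb E\iint|t-s|^{-\beta}\,m_\varepsilon(ds)\,m_\varepsilon(dt)<\infty .
$$
By the Paley–Zygmund and Markov inequalities, there are constants $c_2,C_2>0$ such that, with probability at least $c_2$, the mass of $m_\varepsilon$ is at least $c_2$ and its $\beta$-energy is at most $C_2$. With probability at least $c_2$, this happens for infinitely many $\varepsilon$.

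On that event, a subsequence converges weakly to a nonzero measure of finite $\beta$-energy. By joint continuity of $X$, the limit is carried by $\{t:X_t\in\Gamma\}$. This set is then nonempty, and has dimension at least $\beta$ by Frostman's criterion.

By ergodicity, almost surely the same holds in infinitely many of the intervals $[n,n+1]$. By stationarity and subadditivity, every open time interval is met with positive probability.

**Step 3. Upper bound on the dimension.** Fix any pattern and $\beta>d$. Cover $[0,T]$ by intervals of length $u^8$. By (3.4), the expected number of these intervals that meet $\{t:X_t\in\Gamma\}$ is at most $C_Tu^{-8}p(10u)$. By the definition of $d$ and the monotonicity of $p$, we have $u^{8\beta-8}p(10u)\to0$ along a sequence of powers of $1/4$. So the set has zero $\beta$-dimensional Hausdorff measure, almost surely. $\square$

**Corollary 3.1.**

(a) For every $f$, almost surely no $X_t$ with $t>0$ has more than seven zeros.

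(b) Almost surely $X>0$ on $(0,\infty)\times[0,1]$ if and only if $\int_0^1u^6\psi(u)^{-1}du=\infty$.

(c) The last column of the table in the introduction holds. When $\mathcal T_{k,j}$ is nonempty, its dimension is $1-\frac18(k+2j)$ in the first row, and $1-\frac18(qk+\frac{q+3}2j)$ in the second.

*Proof.* (a) Since $\psi(u)\le u$ on $(0,1]$, we have $p(u)\le u^{k+2j}$.

(b) This integral is the test for $(k,j)=(0,1)$. The test for $(1,0)$ is $\int_0^1u^8\psi^{-2}$. By the Cauchy–Schwarz inequality, if the latter converges then so does the former.

(c) In the first row, $\psi\asymp u$ by Lemma 1.1 (c). In the second, $F(u)-\kappa/(2u^2)$ is bounded, so $\psi\asymp u^{(1+q)/2}$ by Lemma 1.1 (b). In the third, $\lambda(u)\ge u\sqrt{2F(u)}\to\infty$, so $\psi$ vanishes faster than every power of $u$. $\square$

## 4 Reflection and Revuz measures

**Theorem 4.1.** Let $X_0=x\in K_c$. If $\int_0^1u^2f(u)\,du=\infty$, then $\eta=0$ almost surely. Otherwise $\eta$ has infinite total mass almost surely.

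*Proof.* As in [Z2] and [G], we identify the reflection through an integration by parts formula. For the stationary solution, define the Revuz measure $\Sigma$ on $\mathcal C\times[0,1]$ by
$$
\Sigma(H)=\mathbb E\int_{O_{1,2}}H(X_t,\theta)\,\eta(dt,d\theta).
$$
It is carried by the pairs $(x,\theta)$ with $x\in K_c$ and $x(\theta)=0$. By stationarity and ergodicity, it suffices to decide whether $\Sigma=0$.

**Step 1. Integration by parts.** Let $\phi$ be Lipschitz on $\mathcal C$ with bounded support, and let $h\in D(A)$ with $\bar h=0$. Gaussian integration by parts and stationarity give
$$
\mathbb E\int_{O_{1,2}}\phi(X^n_t)\,h(\theta)\,d\xi^n=\int\phi\,\langle f_n(x),h\rangle\,d\nu_n=-\int\big(\partial_h\phi+\phi\,\langle x,Ah\rangle\big)\,d\nu_n .
$$
By (2.2), the random variables on the left are uniformly integrable. The same bound shows that $\Sigma$ and $|f(x(\theta))|\,\nu(dx)\,d\theta$ are finite on bounded sets. In the limit,
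$$
\Sigma(\phi\otimes h)=-\int\big(\partial_h\phi+\phi\,\langle x,Ah\rangle+\phi\,\langle f(x),h\rangle\big)\,d\nu. \tag{4.1}
$$

Let $I$ be a pattern consisting of one set, let $\Theta\subset(0,1)$ be a compact interval, and let $a'>0$. Call $\phi_0:\mathcal C\to[0,1]$ *admissible* if it is Lipschitz, has bounded support, and vanishes when $\min_\Theta x\le a'$.

Apply (4.1) with $\phi=\phi_0\,(1-\varepsilon^{-1}\min_Ix)^+$ and $h=1-\zeta$, where $\zeta$ is a smooth probability density supported in $\Theta$. If $\phi_0(x)>0$ and $\varepsilon<a'$, then $h=1$ at every point where $x<\varepsilon$. In particular, $\partial_h\min_Ix=1$ when $\min_Ix<\varepsilon$. Let $\varepsilon\to0$. Since $\nu(\min x=0)=0$, dominated convergence yields
$$
\int\phi_0\,\mathbf 1_{\{\min_Ix=0\}}\,d\Sigma=\lim_{\varepsilon\to0}\frac1\varepsilon\int\phi_0\,\mathbf 1_{\{\min_Ix<\varepsilon\}}\,d\nu. \tag{4.2}
$$

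**Step 2. The divergent case.** Here $\psi(u)/u\to0$, by Lemma 1.1 (c). So $p(10u)/u\to0$ for both types $(1,0)$ and $(0,1)$. By (3.3), the right side of (4.2) is zero. Countably many sets $\{\phi_0>0,\ \min_Ix=0\}$ cover all the paths in $K_c$ that have a zero. Hence $\Sigma=0$.

**Step 3. The convergent case.** For the type $(1,0)$ we now have $p(u)\asymp u$, so Section 3.2 applies. Take its pattern $I$, its window $J$ and its measures $\sigma_\varepsilon$, and choose $\Theta\subset J\setminus I$.

By the Bessel comparison, $\sup_\varepsilon\sigma_\varepsilon(\min_\Theta x\le2a')\to0$ as $a'\to0$. By the Gaussian domination in Lemma 1.3, $\sup_\varepsilon\sigma_\varepsilon(\max x>L')\to0$ as $L'\to\infty$. So there is an admissible $\phi_0$ with $\inf_\varepsilon\sigma_\varepsilon(\phi_0)>0$. By the Cauchy–Schwarz inequality and (3.7),
$$
\sigma_\varepsilon(\phi_0)^2\le\frac C\varepsilon\int\phi_0\,\mathbf 1_{\{\min_Ix<2\varepsilon\}}\,d\nu .
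$$
Thus the limit in (4.2) is positive, and $\Sigma\ne0$. $\square$

## 5 The second order equation

For $\delta>3$, consider
$$
\partial_tV=\tfrac12\partial_\theta^2V+\frac{(\delta-1)(\delta-3)}{8V^3}+\dot W,\qquad V_t(0)=V_t(1)=0. \tag{5.1}
$$
For $\delta=3$, the drift is replaced by a reflection at $0$ [NP]. The initial condition is continuous and nonnegative, and vanishes at $0$ and $1$.

It is proved in [DMZ] that $V_t$ has at most $4/(\delta-2)$ zeros in $(0,1)$. It is also proved there that one zero occurs if $\delta\le5$, and that three occur if $\delta=3$. The two conjectures in [DMZ, Section 2] state that the number of zeros is strictly less than $4/(\delta-2)$, and that this bound is optimal.

**Theorem 5.1.** Let $\delta\ge3$ and $k\ge1$. Let $\mathcal T_k$ be the set of times $t>0$ at which $V_t$ has at least $k$ zeros in $(0,1)$.

(i) If $k(\delta-2)\ge4$, then $\mathcal T_k$ is almost surely empty.

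(ii) If $k(\delta-2)<4$, then $\mathcal T_k$ meets each open time interval with positive probability. Almost surely it is unbounded and has dimension $1-k(\delta-2)/4$.

In particular, the reflected heat equation has at most three zeros in $(0,1)$, and the solution of (5.1) hits zero there if and only if $\delta<6$.

*Proof.* We use the following results of [NP], [Z1] and [Z2]. The solution is jointly continuous, and is a limit of solutions of equations with Lipschitz nonincreasing drifts. It is reversible for the law $\pi_\delta$ of the $\delta$-dimensional Bessel bridge from $0$ to $0$. Its Dirichlet form is $\frac12\int\|\nabla\phi\|^2d\pi_\delta$.

The approximating flows contract the $L^2$ norm exponentially. So the coupling and the Lyons–Zheng argument of Section 2 give (P1)–(P3), with $\nu=\pi_\delta$, with $\|\cdot\|$ in place of $|\cdot|_{-1}$, and with $\mathcal E(\phi)=\int\|\nabla\phi\|^2d\pi_\delta$.

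Take $F_0(u)=(\delta-1)(\delta-3)/(8u^2)$, $F_1=0$ and $\psi(u)=u^{(\delta-1)/2}$, so that $Q_v$ is the Bessel law. We use only patterns with $j=0$, so $p(u)=u^{k(\delta-2)}$.

By the Markov property of the bridge, the formula of Lemma 1.3 holds with $z$ reduced to the tip values. Up to a constant, $\rho$ is a product of Feynman–Kac kernels across the inner gaps, and of two factors $\psi(y)e^{-y^2/2\tau}$ for the outer gaps. So $\rho$ is bounded, continuous and positive. The proof of Theorem 3.1 now applies with two changes.

In Proposition 3.1, we use $\|\chi_{\ell,r}\|^2\le\ell^{-1}$. This gives $\mathcal E(\phi_u)\le Cu^{-4}p(10u)$.

In Proposition 3.2, there is no mass to restore. We drop the mass condition and the blocks, and use only the coalescing control. Then $\|x-x'\|^2\le Cu^4$, and we may take $t_u=u^4$.

Thus $u^8$ is replaced by $u^4$ throughout. The test becomes $\int_0^1u^3p(u)^{-1}du<\infty$, and the dimension becomes $1-k(\delta-2)/4$. $\square$
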